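\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\title{Every Simply Connected Closed Manifold is Determined by a Finitely Generated Group of Homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
{\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
}

\newcommand{\Rr}{\mathbb{R}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathbb{F}_2}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\homeo}{\operatorname{Homeo}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\conf}{\operatorname{Conf}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\ev}{\operatorname{Ev}}
\newcommand{\hq}{\mathbin{/\!/}}

\begin{document}

\maketitle

\begin{abstract}
A group of homeomorphisms of a closed manifold $M$ determines $M$ if it acts faithfully on no other compact connected manifold of the same or smaller dimension. For every closed connected manifold $M$ of dimension $n\geq 2$ we construct a countable subgroup $G$ of $\homeo_0(M)$ and describe its actions by homeomorphisms on compact manifolds of dimension at most $n$. On each component of its support, such an action is semi-conjugate by a cell-like map to a lift of the standard action to a cover of $M$. Since $G$ lies in a finitely generated simple group of homeomorphisms, it follows that $M$ is determined by a finitely generated group if it is simply connected or a Lie group. We also show that the group of boundary fixing homeomorphisms of the $n$-disc has a finitely generated subgroup that acts faithfully on no compact manifold of smaller dimension.
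\end{abstract}

\section{Introduction}

\begin{defn}
Let $M$ be a closed connected manifold. A subgroup of $\homeo(M)$ \emph{determines} $M$ if every compact connected manifold $N$ with $\dim N\leq\dim M$ on which it acts faithfully is homeomorphic to $M$.
\end{defn}

All manifolds are topological and all actions are by homeomorphisms. The \emph{support} of an action is the open set of points moved by some element. A proper surjection is \emph{cell-like} if each fibre is null-homotopic in each of its neighbourhoods. We write $\ev(M)$ for the image of the evaluation map $\pi_1(\homeo_0(M))\to\pi_1(M)$.

Kim, Koberda and de la Nuez Gonz\'alez ask in Question 1.4 of \cite{KKN} for conditions under which $\homeo(M)$ has a finitely generated, or countable, subgroup that acts faithfully with a dense orbit on no other compact manifold of the same dimension. Theorem \ref{thm:intro} produces such a group for every simply connected closed manifold, and needs no hypothesis on orbits.

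\begin{thm}\label{thm:intro}
Let $M$ be a closed connected manifold of dimension $n\geq2$. There are groups $G\leq\Gamma\leq\homeo_0(M)$, with $\Gamma$ finitely generated and simple, such that the following hold for every non-trivial action of $\Gamma$ on a compact connected manifold $N$ with $\dim N\leq n$.
\begin{enumerate}
\item\label{pt:structure} The dimension of $N$ is $n$. Each component $O$ of the support of $G$ is homeomorphic to a cover $M'$ of $M$ with $\ev(M)\leq\pi_1(M')$. The action of $G$ on $M$ lifts to $M'$ and there is a $G$-equivariant cell-like map $O\to M'$.
\item\label{pt:cover} If $\ev(M)$ has finite index in $\pi_1(M)$, or if $G$ has no fixed point in $N$, then $N$ is homeomorphic to a finite cover of $M$ to which the action of $\homeo_0(M)$ lifts.
\end{enumerate}
In particular $\Gamma$ determines $M$ whenever $\ev(M)=\pi_1(M)$, for instance when $M$ is simply connected or a Lie group.
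\end{thm}
\begin{proof}
Take the group $G$ defined in Section \ref{sec:euclid} and the group $\Gamma$ of Lemma \ref{lem:fg}. A non-trivial action of $\Gamma$ is faithful, so Point \ref{pt:structure} follows from Theorem \ref{thm:main}. Under either hypothesis of Point \ref{pt:cover} the set $O$ is compact and so equals $N$. The group $\homeo_0(M)$ acts on $M'$ by lifting isotopies because $\ev(M)\leq\pi_1(M')$. If $\ev(M)=\pi_1(M)$ then $M'=M$.
\end{proof}

Covers have to appear in the statement. For example, if $M$ is hyperbolic then $\homeo_0(M)$ acts on the compactified universal cover fixing the boundary, and hence acts faithfully on every $n$-manifold (see \cite{CM}). We do not treat manifolds $M$ with boundary, and when $\ev(M)\neq\pi_1(M)$ we do not decide which covers can be excluded by using homeomorphisms outside $\homeo_0(M)$.

The bound on dimension is already visible in a disc.

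\begin{thm}\label{thm:disc}
For $n\geq2$ the group $\homeo(I^n;\partial I^n)$ has a $2$-generated subgroup that acts faithfully on no compact manifold of dimension less than $n$.
\end{thm}
\begin{proof}
By Lemma \ref{lem:fg} some $2$-generated subgroup contains a copy of the group $Q$ of Section \ref{sec:euclid}. Apply Theorem \ref{thm:local}, after doubling the manifold if it has boundary.
\end{proof}

The case $n=2$ of Theorem \ref{thm:disc} is, apart from the number of generators, due to Hyde \cite{Hyde} for the interval and to Triestino \cite{Tri} for the circle. Sharp bounds on dimension for actions by homeomorphisms have otherwise come from finite subgroups, as in \cite{BV}, and $\homeo(I^n;\partial I^n)$ is torsion-free.

The closest result to Theorem \ref{thm:intro} is the classification by Chen and Mann \cite{CM} of the actions of the whole of $\homeo_0(M)$ in dimensions at most $n$. Their proof uses automatic continuity, which says nothing about a countable subgroup. The reconstruction theorems of Rubin \cite{Rubin} and of Koberda and de la Nuez Gonz\'alez \cite{KN} do apply to countable groups, but they assume that the action on $N$ is locally dense or locally approximating.

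Hyde's proof in \cite{Hyde} has three ingredients. An element is dominated by any element conjugating it to its inverse. Periodic homeomorphisms of the plane supply many such relations inside a disc. Finally, a symmetry exchanges two objects of which one must dominate the other. We use the same three ingredients, with Borsuk--Ulam arguments in place of the order. Section \ref{sec:gen} concerns group actions in general. In Section \ref{sec:euclid} we show that, of two commuting groups of periodic homeomorphisms, exactly one dominates on each component of their joint support. In Section \ref{sec:closed} we use this to build a map to $M$.

\subsection*{Acknowledgements}
Several other ideas are borrowed. Reading Hyde's argument in terms of supports is due to Triestino \cite{Tri}. Le Roux \cite{LR} used an index of the relation $aba^{-1}=b^{-1}$ to study free actions on the plane. Lemma \ref{lem:swap} imitates the localisation arguments of Smith theory \cite{Borel}, and the choice of a maximal component in Lemma \ref{lem:dominant} imitates Witte \cite{Witte}. The commutator trick in Lemma \ref{lem:fg} is classical; see \cite{LRM}.

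\section{General Approach}\label{sec:gen}

Homology and cohomology have coefficients in $\Ff$ unless we say otherwise. Groups act on the left, $[g,h]=ghg^{-1}h^{-1}$, and $X\hq K$ is the Borel construction of an action of a discrete group $K$ on $X$. In this section $N$ is a closed connected $n$-manifold and $\conf(N)$ is the complement of the diagonal in $N\times N$. Throughout, $m=2n+1$.

Call a group \emph{inert} if it is perfect and has no non-trivial finite quotient. A group generated by inert subgroups is inert.

\begin{lem}\label{lem:inert}
Let an inert group $Q$ act on $N$, fixing the complement of an open set $U$ pointwise. Then $Q$ acts trivially on $H_*(U)$, and so preserves each component of $U$. If $Q$ is also acyclic then $U\to U\hq Q$ is a homology isomorphism.
\end{lem}
\begin{proof}
By duality it is enough to consider the middle term of the exact sequence
\[\check H^{j-1}(N\setminus U)\to H^j_c(U)\to H^j(N).\]
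The action is trivial on the first term, and also on the last because that is finite. So the action on the middle term factors through an abelian group and is trivial. The last statement follows from the Serre spectral sequence.
\end{proof}

Define
\[K_l=\left\langle a_1,\dots,a_l \;\middle|\; a_{i+1}a_ia_{i+1}^{-1}=a_i^{-1},\ [a_i,a_j]=1\text{ for }|i-j|\geq2\right\rangle,\]
so that $K_l=K_{l-1}\rtimes\langle a_l\rangle$. Let $\chi:K_l\to\{\pm1\}$ send $a_1$ to $-1$ and the other generators to $1$, and let $w\in H^1(K_l)$ be the corresponding class.

The \emph{standard action} of $K_l$ on $[0,1]$ is defined recursively from the trivial group $K_0$. Induce the standard action of $K_{l-1}$ up to $K_l$, place the intervals $a_l^j[0,1]$ end to end in the order of $j\in\Zz$, and add two endpoints. The translates of the open interval we began with are the \emph{gaps}. They are permuted simply transitively, and elements carrying a gap to an adjacent gap have $\chi=-1$.

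\begin{lem}\label{lem:height}
$w^l\neq0$ in $H^l(K_l)$.
\end{lem}
\begin{proof}
This is clear for $l=1$. For $l\geq 2$ the space $BK_l$ is a circle bundle over the classifying space of $\langle a_2,\dots,a_l\rangle\cong K_{l-1}$, and $w$ is non-zero on the fibre. Let $w'$ be the class dual to $a_2$. Map $K_l$ to $\langle r,r'\mid r^2,r'^2\rangle$ by $a_1\mapsto r'r$ and $a_2\mapsto r$, killing the other generators. The classes dual to $r'$ and $r$ have product zero and pull back to $w$ and $w+w'$. Hence $w^l=w\,w'^{\,l-1}$, which is non-zero by induction and the Leray--Hirsch theorem.
\end{proof}

Let $K$ be any group with a character $\chi:K\to\{\pm1\}$, and again write $w$ for its class. A homomorphism $\rho:K\to Q$ \emph{reverses} $b\in Q$ if $\rho(k)b\rho(k)^{-1}=b^{\chi(k)}$ for all $k$. A subgroup $H$ of $Q$ is \emph{saturated} if it contains every element of $Q$ that is reversed by a homomorphism $K_m\to H$. The next lemma takes the place of Lemma 2.1(4) of \cite{Hyde}.

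\begin{lem}\label{lem:reverse}
Let an inert acyclic group $Q$ act on $N$. Then:
\begin{enumerate}
\item\label{pt:nil} If $\rho:K\to Q$ reverses $b$ then $w^m=0$ in $H^*(\supp(b)\hq K)$.
\item\label{pt:sat} The stabiliser of each point of $N$ is saturated.
\end{enumerate}
\end{lem}
\begin{proof}
Let $X$ be the $2n$-manifold of unordered pairs of distinct points of $N$. Its homology is finite, by duality in $N\times N$ and the Gysin sequence. So $Q$ acts trivially on it and $H^m(X\hq Q)=H^m(X)=0$.

Put $\rho'(k)=\rho(k)$ if $\chi(k)=1$ and $\rho'(k)=b\rho(k)$ otherwise. Then $\rho'$ is a homomorphism, and $\rho'(k)$ carries $(y,by)$ to $(\rho(k)y,b\rho(k)y)$ or to its transpose according to the sign of $\chi(k)$. Thus $y\mapsto\{y,by\}$ induces a map $\supp(b)\hq K\to X\hq Q$ which pulls the class of the double cover $\conf(N)\to X$ back to $w$. This proves Point \ref{pt:nil}.

A point of $\supp(b)$ fixed by $K_m$ would give a section of $\supp(b)\hq K_m\to BK_m$. So Point \ref{pt:sat} follows from Point \ref{pt:nil} and Lemma \ref{lem:height}.
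\end{proof}

\begin{lem}\label{lem:swap}
Let an inert acyclic group $Q$ act on $N$, fixing the complement of a non-empty connected open set $O$ pointwise. Let $K=K_l^n$ act through a homomorphism to $Q$, and let $\eta$ be a homeomorphism of $O$ commuting with $Q$. Let $Z_0$ and $Z_1$ be disjoint closed $K$-invariant subsets of $O$, possibly empty, which are exchanged by $\eta$. If $u\in H^*(K)$ vanishes on $(O\setminus(Z_0\cup Z_1))\hq K$ then $u^2=0$.
\end{lem}
\begin{proof}
By Lemma \ref{lem:inert} the map $O\hq K\to BK\times(O\hq Q)$ of fibrations over $BK$ is a homology isomorphism. So $H^*(O\hq K)=H^*(K)\otimes H^*(O\hq Q)$. Killing the positive degrees of the second factor gives a retraction of rings $\varepsilon:H^*(O\hq K)\to H^*(K)$ with $\varepsilon\eta^*=\varepsilon$.

By the relative Mayer--Vietoris sequence $u=u_0+u_1$ in $H^*(O\hq K)$, where $u_i$ vanishes on $(O\setminus Z_i)\hq K$. Then $\eta^*u_i$ vanishes on $(O\setminus Z_{1-i})\hq K$, so $u_i\cdot\eta^*u_i=0$ and $\varepsilon(u_i)^2=0$. Hence $u^2=\varepsilon(u_0)^2+\varepsilon(u_1)^2=0$.
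\end{proof}

We will recognise proper maps by the following lemma. A \emph{box} in $\Rr^n$ is a product of non-empty bounded intervals, and we count a point as a closed interval.

\begin{lem}\label{lem:proper}
Let $R$ be $\Ff$ or $\Zz$, let $U$ be a connected $R$-orientable $n$-manifold without boundary and let $f:U\to\Rr^n$ be continuous. Suppose $H_*(f^{-1}B;R)\to H_*(U;R)$ is an isomorphism for every open box $B$ with rational vertices. Then $f$ is a proper surjection and $U$ is $R$-acyclic.
\end{lem}
\begin{proof}
For a box $X$ put $h^q(X)=\check H^q_c(f^{-1}X;R)$. By direct limits and duality, inclusions of open boxes induce isomorphisms, and $h^q(B)\cong H_{n-q}(U;R)$ for $B$ open. We repeatedly use the exact sequence of a closed subset and its complement. It shows first that $h^*(X)=0$ if one factor of $X$ is half-open and the rest are open. A closed interval is the complement of two open intervals in a third, so the same is true if each remaining factor is either open or closed.

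Changing one factor at a time, we deduce that restriction between closed boxes is an isomorphism and that
\[h^q(\text{point})\cong h^{q+n}(B)\cong H_{-q}(U;R).\]
Taking $q<0$ shows that $U$ is $R$-acyclic. Taking $q=0$ shows that for each closed box $X$ the space $f^{-1}X$ has exactly one non-empty compact open subset $Z_X$, and that $Z_{X'}\cap f^{-1}X=Z_X$ when $X\subseteq X'$. The union of the $Z_X$ is therefore open and closed in $U$. So $Z_X=f^{-1}X$ for every $X$.
\end{proof}

\section{The Group of Compactly Supported Homeomorphisms of Euclidean Space}\label{sec:euclid}

From now on $M$ is a closed connected manifold of dimension $n\geq2$. We use the following known results.
\begin{itemize}
\item (Fragmentation \cite{EK}.) Given an open cover of a manifold, every compactly supported isotopy from the identity is a product of such isotopies, each compactly supported in a member of the cover.
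\item For $k\geq1$ the group $\homeo_c(\Rr^k)$ is simple \cite{And} and acyclic \cite{Mather}.
\item (Thurston's theorem \cite{Thurston,McDuff}.) If $X$ is the interior of a compact smooth manifold then the homotopy fibre of $B\homeo_c(X)^\delta\to B\homeo_c(X)$ is acyclic. The superscript indicates the discrete topology.
\end{itemize}

We want a countable group that is closed under all the constructions below, and we obtain it from the L\"owenheim--Skolem theorem. Fix a countable elementary submodel $\MM$, with $M\in\MM$, of the sets of hereditary cardinality less than some large regular cardinal. If an object exists with a property whose parameters lie in $\MM$ then one exists in $\MM$, and a countable set in $\MM$ is a subset of $\MM$.

\emph{Unless we say otherwise, all homeomorphisms and open subsets of $M$, of Euclidean spaces, of intervals and of tori, and all auxiliary functions on these spaces, are taken in $\MM$. Groups of such homeomorphisms are intersected with $\MM$.} No restriction is placed on actions on $N$. The open sets in $\MM$ form a basis. Fragmentation, perfectness, simplicity and acyclicity survive, since each instance asserts the existence of finitely many elements.

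A \emph{ball} is an open set homeomorphic to $\Rr^n$. A \emph{chart} is a ball identified with $\Rr^n$, and a \emph{round} ball is a bounded Euclidean ball in a chart. For an open set $X$ let $G(X)$ be the group of time-one maps of isotopies compactly supported in $X$. Put
\[G=G(M)\qquad\text{and}\qquad Q=G(\Rr^n).\]
By the Alexander trick $G(B)=\homeo_c(B)\cong Q$ for every ball $B$. This group is simple, inert and acyclic.

Let $T=\Rr^n/\Zz^n$. For $X\subseteq T$ open, lift the isotopies compactly supported in $X$ to isotopies of $\Rr^n$ starting at the identity, and let $P(X)$ be the group of their time-one maps. Put $P=P(T)$. If $B\subseteq T$ is a ball then $P(B)\cong G(B)$, so $P$ is inert. As in \cite{Hyde}, conjugation by $x\mapsto x/(1+|x|)$ turns a homeomorphism of $\Rr^n$ with bounded displacement into a boundary fixing homeomorphism of the unit disc. We call this \emph{compactifying}. It embeds $P$ in $Q$.

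Suppose $K_l$ acts on a manifold and $B$ is an open set whose translates $kB$ are pairwise disjoint, with components of diameter tending to zero. For $g$ supported in $B$ let $\delta(g)$ equal $kg^{\chi(k)}k^{-1}$ on each $kB$, and let $\delta_\pm(g)$ equal $kgk^{-1}$ on those $kB$ with $\chi(k)=\pm1$. Extend these by the identity. Then $K_l$ reverses $\delta(g)$, the maps $\delta_\pm$ are homomorphisms, and
\begin{equation}\label{eq:three}
\delta_+([g,h])=\delta(g)\,\delta(h)\,\delta((hg)^{-1}),\qquad \delta_-(g)=a_1\delta_+(g)a_1^{-1}.
\end{equation}
So $\delta_+([g,h])$ and $\delta_-([g,h])$ are each products of three reversed elements.

\begin{lem}\label{lem:ball}
Let $H$ be a saturated subgroup of $Q$ and let $B$ be a ball. Then $G(B)\leq H$ in each of the following cases.
\begin{enumerate}
\item\label{pt:copy} There is a homomorphism $\varphi:G(B)\to H$ such that $\varphi(g)$ agrees with $g$ on $B$.
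\item\label{pt:wander} There is a homomorphism $K_m\to H$ for which the translates of $B$ are pairwise disjoint, with diameters tending to zero.
\end{enumerate}
The same holds for $P$ and $P(B)$, where $B$ is a ball in $T$.
\end{lem}
\begin{proof}
In Case \ref{pt:copy}, if $\rho:K_m\to G(B)$ reverses $b\in G(B)$ then so does $\varphi\rho$, and hence $b\in H$. The set of such $b$ is invariant under conjugation in the simple group $G(B)$, so we need only find a non-trivial one. Extend the standard action of $K_m$ by the identity to $\Rr$ and act diagonally on $\Rr^n$. Form $\delta(g)$ for some $g\neq1$ compactly supported in a product of gaps, and compactify.

In Case \ref{pt:wander} we may take $\varphi=\delta_+$, by \eqref{eq:three} and perfectness. The proof for $P$ is the same.
\end{proof}

Fix $l=24m^2$. Divide the circle $\Rr/\Zz$ into two arcs and let $K_l$ act in the standard way on both. We call this the \emph{outer} action. Let $B$ be the union of one gap from each arc, and let $K_m$ act in the standard way on both intervals of $B$. We call $a\mapsto\delta_+(a)\delta_-(a)$ the \emph{inner} action of $K_m$. An increasing homeomorphism of an interval is conjugate to its square and so is a commutator. Therefore there is a set $\mathcal R$ of at most $6m$ homeomorphisms, all reversed by the outer action, which generate a group containing the image of the inner action. All these homeomorphisms fix the ends of the two arcs, and we lift them to $\Rr$ so as to fix the lifts of these ends. Applied to any one coordinate of $\Rr^n$, they give elements of $P$.

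From now on a gap in the circle means a gap of the inner action. Let $C$ be the countable closed set of points in no gap. By construction there are closed sets $C=C_0\supset C_1\supset\dots\supset C_{l+m+1}=\emptyset$ such that $C_{l+m}$ has two points and, for $s<l+m$, each component of the complement of $C_{s+1}$ can be identified with $\Rr$ so that it meets $C_s$ in $\Zz$.

Let $V\subseteq T$ be the closed Euclidean ball of radius $1/100$ about $0$. After conjugating by a homeomorphism of the circle we may assume that one gap $I$ is so long that the slabs $\{x_i\in I\}$, for $1\leq i\leq n$, cover $T\setminus V$.

\begin{lem}\label{lem:slab}
Let $H$ be a saturated subgroup of $P$ containing the inner action of $K_m$ on each of the $n$ coordinates. Then $P(T\setminus V)\leq H$.
\end{lem}
\begin{proof}
By fragmentation and symmetry it is enough to show $P(X)\leq H$ for $X=\{x_1\in I\}$. Lemma \ref{lem:ball}, applied to the diagonal action of $K_m$, gives $P(B)\leq H$ for every product of gaps $B$. So it is enough to show that each point of $X$ is carried by some $h\in H$ into such a $B$, for then the sets $h^{-1}B$ cover $X$ and $P(h^{-1}B)\leq H$.

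For $a\in\homeo_c(I)$ let $\hat a$ be $\delta_+(a)$, formed with the inner action and applied to the first coordinate. By \eqref{eq:three} we have $\hat a\in H$.

Fix $j\neq1$. A \emph{shear} is a $\Zz^n$-periodic homeomorphism that changes only $x_j$, by an amount depending only on $x_1$ and $x_j$, and is the identity for $x_1$ outside a compact subset of $I$. Shears lie in $P$, by the linear isotopy. For a flow $\psi$ on the circle and a function $\theta$ let $\psi^\theta$ replace $x_j$ by $\psi^{\theta(x_1)}(x_j)$. Say $\psi$ has \emph{level} $s$ if its fixed set is $C_s$ and each point of $C_s\setminus C_{s+1}$ is a sink or a source. Say $\psi$ is \emph{available} if $\psi^\theta\in H$ for every continuous $\theta$ with compact support in $I$.

There is an available flow of level $0$. To get one, choose a flow without fixed points on one gap from each $K_m$-orbit and extend it by the rule $k\psi^tk^{-1}=\psi^{\chi(k)t}$. Adjacent gaps then flow in opposite directions, and every $\psi^\theta$ is reversed by the inner action on $x_j$.

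Suppose $\psi$ is available of level $s$. Let $S_+$ be the group of shears that move $x_j$ only within some union of compact intervals, one in the basin of each sink. Define $S_-$ in the same way using sources. We claim that $S_+$ and $S_-$ lie in $H$. Since time can be reversed we consider only $S_+$.

Take $g,g'\in S_+$, both trivial for $x_1$ outside a compact interval $J\subseteq I$. Choose a standard action of $K_m$ on a compact subinterval of $I$ with a gap $I'$ containing $J$. Choose a continuous function $\beta$ that is compactly supported in $I'$ and equals $1$ on $J$. Writing $|k|$ for word length, put $c(kx)=|k|^{1/2}\beta(x)$ for $x\in I'$ and $k\in K_m$, and put $c=0$ elsewhere. The function $c$ is not continuous. However $c\circ a-c$ is continuous for each $a\in K_m$, because $|ak|^{1/2}-|k|^{1/2}\to0$ as $|k|\to\infty$. Hence
\[\rho(a)=\psi^c\,\hat a\,\psi^{-c}=\hat a\,\psi^{c\circ a-c}\]
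defines a homomorphism $K_m\to H$.

Let $b$ equal $\rho(k)g^{\chi(k)}\rho(k)^{-1}$ where $x_1\in kI'$, and the identity elsewhere. For $x_1\in kI'$ it moves $x_j$ only within the images under $\psi^{|k|^{1/2}}$ of the intervals supporting $g$. The lengths of these images tend to zero uniformly as $|k|\to\infty$, since each interval converges to its sink and only finitely many basins are longer than a given positive number. So $b$ is continuous, and is a shear. It is reversed by $\rho$, so $b\in H$. For $t\in\homeo_c(I')$ it follows that $[g,\hat t\,]=[b,\hat t\,]\in H$. Choosing $t$ and $t'$ with $J$, $tJ$ and $t'J$ pairwise disjoint gives
\[[g,g']=[[g,\hat t\,],[g',\hat t'\,]]\in H.\]
It remains to see that $S_+$ is perfect. Choose $r\in S_+$ which, for $x_1\in J$, is independent of $x_1$ and has powers carrying the intervals supporting $g$ to pairwise disjoint intervals. Then $g_\infty=\prod_{i\geq0}r^igr^{-i}$ lies in $S_+$ and $g=[g_\infty,r]$. This proves the claim.

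If $s<l+m$, let $\psi'$ act by unit speed translation on each component $\Rr$ of the complement of $C_{s+1}$, with directions alternating so that $\psi'$ has level $s+1$. Suppose $|\theta|\leq1/10$. Let $g$ agree with $(\psi')^{\theta}$ for $x_j\in[p-\frac12,p+\frac12]$, for each sink $p$ of $\psi$. Let it be the identity outside the intervals $[p-\frac34,p+\frac34]$ and affine in $x_j$ in between. Then $g\in S_+$ and $g^{-1}(\psi')^{\theta}\in S_-$, so $(\psi')^{\theta}\in H$. Taking powers shows that $\psi'$ is available.

By induction every point of $C$ is a sink or a source of an available flow. By the claim, if $x\in X$ and $x_j\in C$ then some shear in $H$ moves $x_j$ off $C$. Doing this for $j=2,\dots,n$ carries $x$ into a product of gaps.
\end{proof}

We next define a linking number for points fixed by $P(T\setminus V)$. Let $\Lambda=G(\square)$, where $\square=(-\frac12,\frac12)^n$, and let $\Lambda_V=G(\square\setminus V)$. For $|v|\leq1/4$ let $h_v$ be the time-one map of the constant vector field $v$ multiplied by a fixed smooth cut-off function, chosen so that $h_v$ is translation by $v$ near $V$. Put $\EE=\Lambda/\Lambda_V$ and $e_v=h_v\Lambda_V$. Since $n\geq2$, any two disjoint translates $V+v$ and $V+v'$ can be slid to any other two. So the corresponding pairs $(e_v,e_{v'})$ lie in a single $\Lambda$-orbit $\EE_2\subseteq\EE\times\EE$, which is invariant under transposition. We regard $\EE$ and $\EE_2$ as discrete.

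\begin{lem}\label{lem:sphere}
There are an acyclic complex $A$, a subcomplex $Y$ with the homology of $S^{n-1}$, a free involution $\iota$ of $Y$, and maps $\alpha:A\to\EE\hq\Lambda$ and $\alpha_2:Y\to\EE_2\hq\Lambda$, such that $\alpha_2$ carries $\iota$ to the transposition and has first coordinate $\alpha|_Y$.
\end{lem}
\begin{proof}
We first work with the full groups, not intersected with $\MM$. Fix $v_0$ of length $1/8$ and let $\Sigma$ be the stabiliser of the set $\{e_{v_0},e_{-v_0}\}$. The identity components of $\Sigma$ and $\Lambda_V$ are those of the groups of compactly supported homeomorphisms of a cube with two holes and with one hole. So by Thurston's theorem $B\Sigma^\delta\to B\Sigma$ and $B\Lambda_V^\delta\to B\Lambda_V$ have acyclic homotopy fibres.

The pairs $(\pm v,g)$ with $|v|=1/8$ and $g\{e_{v_0},e_{-v_0}\}=\{e_v,e_{-v}\}$ form a principal $\Sigma$-bundle over $\Rr P^{n-1}$. Take the homotopy pullback of $B\Sigma^\delta\to B\Sigma$ along its classifying map, and let $Y$ be the double cover lying over $S^{n-1}$. Then $Y$ has the homology of $S^{n-1}$. The corresponding double cover of $B\Sigma^\delta$ is $\EE_2\hq\Lambda$, and this gives $\alpha_2$.

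The composite $Y\to\EE\hq\Lambda\simeq B\Lambda_V^\delta\to B\Lambda_V$ classifies the pullback of the bundle $\{(v,g)\mid ge_0=e_v\}$ over $S^{n-1}$, which has the section $v\mapsto h_v$. So the first coordinate of $\alpha_2$ lifts to the homotopy fibre. Let $A$ be the mapping cylinder of the lift.

Finally, use simplicial models. Since cycles and bounding chains are finite we may shrink $A$ and $Y$ to countable complexes with the same homology. By elementarity we may then choose all the data in $\MM$.
\end{proof}

Let $Q$ act on a closed connected $n$-manifold $N$. Put $E=N\hq Q$ and $F=\conf(N)\hq Q$. We treat the natural map $F\to E\times E$ as an inclusion by means of a mapping cylinder. By Lemma \ref{lem:inert} the map $(N\times N)\hq Q\to E\times E$ is a homology isomorphism. So $H^j(E\times E,F)$ vanishes for $j<n$, and for $j=n$ it has a single non-zero element $\tau$, the Thom class of the diagonal.

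In what follows $h$ and $h'$ denote elements $h_v$ with $|v|=1/4$. Let $\theta:\Lambda\to Q$ be a homomorphism, and let $y,y'\in N$ be fixed by $\theta(\Lambda_V)$ and satisfy $y\neq\theta(h)y'$. The orbit maps $\EE\to N$ at $y$ and $y'$ then send $\EE_2$ into $\conf(N)$. In particular the last condition does not depend on $h$. Embedding $Y$ in $A\times A$ by $t\mapsto(t,\iota t)$, we obtain a map of pairs $(A\times A,Y)\to(E\times E,F)$. Define
\[\lk_\theta(y,y')\in H^n(A\times A,Y)=H^{n-1}(Y)=\Ff\]
to be the pullback of $\tau$.

\begin{lem}\label{lem:link}
The linking number has the following properties wherever it is defined.
\begin{enumerate}
\item\label{pt:const} It is a locally constant function of $(y,y')$.
\item\label{pt:conj} $\lk_{q\theta q^{-1}}(qy,qy')=\lk_\theta(y,y')$ for $q\in Q$.
\item\label{pt:self} $\lk_\theta(y,y)=1$.
\item\label{pt:sum} Suppose $\theta_1$ and $\theta_2$ have commuting images, $y$ is fixed by $\theta_1(\Lambda_V)$ and $\theta_2(\Lambda_V)$, and $y\neq\theta_1(h)\theta_2(h)y$. Then for every choice of $h$ and $h'$
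\[\lk_{\theta_1}(y,\theta_2(h)y)+\lk_{\theta_2}(y,\theta_1(h')y)=1.\]
\end{enumerate}
\end{lem}
\begin{proof}
We take the points in turn.
\begin{enumerate}
\item The generator of $H_n(A\times A,Y)$ is carried by a pair $(A_0\times A_0,Y_0)$ of finite complexes. The points $y$ and $y'$ give sections of an $N$-bundle over $A_0$, and nearby points give uniformly close sections. Since $N$ is locally contractible, close sections are homotopic through close sections. By compactness the two coordinates remain distinct over $Y_0$ during these homotopies.

\item Conjugation by $q$ induces an automorphism of the pair $(E\times E,F)$, and it must fix $\tau$.

\item When $y=y'$ the map of pairs is equivariant for the transposition. The class $\tau$ lifts to the equivariant Thom class of the diagonal. At a point of the diagonal this restricts to the Euler class of the antipodal action on $\Rr^n$, which generates $H^n(\Zz/2)$. So its pullback to $H^n_{\Zz/2}(A\times A,Y)$ is non-zero. This group injects into $H^n(A\times A,Y)$ because $H^j(A\times A,Y)=0$ for $j<n$.

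\item The orbit map $\EE\times\EE\to N$ of $\Lambda\times\Lambda$ at $y$ gives a map $\EE_2\times\EE_2\to\conf(N)$, and so a map of pairs $(A^4,Y\times Y)\to(E\times E,F)$. Pull $\tau$ back to $H^{n-1}(Y\times Y)$. Its value on the diagonal is $\lk_{\theta_1\theta_2}(y,y)=1$. The diagonal is homologous to $Y\times\{t\}+\{t\}\times Y$ for a vertex $t$. Write $\alpha_2(t)=(ge_0,ghe_0)$. The value on $Y\times\{t\}$ is $\lk_{\theta_1}(\theta_2(g)y,\theta_2(gh)y)$, which equals $\lk_{\theta_1}(y,\theta_2(h)y)$ by Point \ref{pt:conj}. The other term is symmetric. \qedhere
\end{enumerate}
\end{proof}

Compactify $P$ and translate it to get copies $P_1$ and $P_2$ in $Q$, supported in two disjoint closed unit discs. Fix $\eta\in Q$ that carries each disc onto the other by a translation. Conjugation by $\eta$ exchanges $P_1$ and $P_2$.

\begin{thm}\label{thm:local}
The group $Q$ has the following properties.
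\begin{enumerate}
\item\label{pt:noswap} If $Q$ acts on a closed connected $n$-manifold $N$ then $\eta$ preserves no component of the support of $P_1P_2$ in $N$.
\item\label{pt:low} Every action of $Q$ on a closed manifold of dimension less than $n$ is trivial.
\end{enumerate}
\end{thm}
\begin{proof}
Let $Q$ act on $N$ and let $O$ be a component of the support of $P_1P_2$. By Lemma \ref{lem:inert} it is invariant under $P_1P_2$.

The group of increasing homeomorphisms of $\Rr$ commuting with integer translations is inert by fragmentation. It is acyclic because its classifying space is the homotopy fibre in Thurston's theorem for the circle. Its $n$th power acts coordinatewise on $\Rr^n$ and so lies in $P$. Let $Q'$ be the diagonal copy of this power in $P_1P_2$. Then $Q'$ is inert and acyclic and commutes with $\eta$. The outer actions on the $n$ coordinates map $K=K_l^n$ to $Q'$. Let $w_i\in H^1(K)$ be the class $w$ of the $i$th factor. When we apply Lemma \ref{lem:swap} we let $Q'$ act as it does on $O$ and trivially elsewhere. This is continuous because $Q'$ fixes the frontier of $O$.

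Apply each element of $\mathcal R$ to each coordinate in each of $P_1$ and $P_2$, and let $Z$ be the set of points of $O$ fixed by all the resulting elements. The set $Z$ is invariant under the outer actions in $P_1$ and in $P_2$ separately. There are at most $12m$ elements for the $i$th coordinate, and by Lemma \ref{lem:reverse} the class $w_i^m$ vanishes on the Borel construction of the support of each. Hence
\[u=(w_1\cdots w_n)^{12m^2}\quad\text{vanishes on}\quad(O\setminus Z)\hq K.\]
On the other hand $u^2\neq0$, by Lemma \ref{lem:height} and the choice of $l$. Lemma \ref{lem:swap}, with the identity map and two empty sets, shows that $Z\neq\emptyset$.

Let $\theta_i:\Lambda\cong P(\square)\to P_i$ be the natural map and let $y\in Z$. By Lemmas \ref{lem:reverse} and \ref{lem:slab} the point $y$ is fixed by both groups $P_i(T\setminus V)$. If $y=\theta_1(h)\theta_2(h)y$ then $y$ is also fixed by both groups $P_i(T\setminus hV)$, and so by $P_1P_2$. This is false. So Point \ref{pt:sum} of Lemma \ref{lem:link} applies, and the functions
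\[\lambda_1(y)=\lk_{\theta_1}(y,\theta_2(h)y),\qquad\lambda_2(y)=\lk_{\theta_2}(y,\theta_1(h')y)\]
on $Z$ satisfy $\lambda_1+\lambda_2=1$. They are therefore independent of $h$ and $h'$. They are also locally constant.

We show that they are $K$-invariant. Let $k\in P_2$ belong to the outer action on the $i$th coordinate. Choose $v$ of length $1/4$ along a different coordinate axis and let $t\in P_2$ be translation by $v$. Then $t$ commutes with $k$. Also $\theta_2(h_v)^{-1}t\in P_2(T\setminus V)$, as we see by shrinking $v$ to zero, so $t$ agrees with $\theta_2(h_v)$ on $Z$. Since $k$ commutes with $P_1$,
\[\lambda_1(ky)=\lk_{\theta_1}(ky,tky)=\lk_{\theta_1}(ky,kty)=\lk_{\theta_1}(y,ty)=\lambda_1(y).\]
Symmetrically $\lambda_2$ is invariant under the outer actions in $P_1$. As $\lambda_1+\lambda_2=1$, both functions are $K$-invariant.

Suppose $\eta O=O$. Then $\eta Z=Z$, and $\lambda_1(\eta y)=\lambda_2(y)$ by Point \ref{pt:conj} of Lemma \ref{lem:link}. So $\eta$ exchanges the two level sets of $\lambda_1$, and Lemma \ref{lem:swap} gives $u^2=0$. This contradiction proves Point \ref{pt:noswap}.

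Suppose Point \ref{pt:low} fails. Passing to a component and multiplying by a torus, we get a faithful action on a closed connected $(n-1)$-manifold $N_0$. Apply the above to $N=N_0\times S^1$, with trivial action on the circle. Take $y\in Z$ and $\theta=\theta_1\theta_2$, and let $y'\neq y$ differ from $y$ only in the circle coordinate. The map defining $\lk_\theta(y,y')$ factors through the pair $((N_0\hq Q)^2,N_0^2\hq Q)$, which has no cohomology by Lemma \ref{lem:inert}. So $\lk_\theta(y,y')=0$ for $y'$ arbitrarily near $y$, contrary to Points \ref{pt:const} and \ref{pt:self} of Lemma \ref{lem:link}.
\end{proof}

We record one more property of $Q$.

\begin{lem}\label{lem:homotopy}
Let $Q$ act on a closed manifold $N$, with support in a compact subset of an open set $U$. Then each element of $Q$ is homotopic to the identity as a map $U\to U$, by a homotopy that is stationary outside a compact set.
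\end{lem}
\begin{proof}
There are only countably many closed manifolds up to homeomorphism \cite{CK}, so we may assume $N\in\MM$. Choose a compact set $X$ containing the support and an open set $U_0$, both in $\MM$, with $X\subseteq U_0\subseteq U$. Let $\Omega$ be the group of all homeomorphisms of $N$, in $\MM$ or not, that are the identity off $X$. Let $\Omega_0$ be the normal subgroup of those homotopic to the identity in $U_0$ relative to $U_0\setminus X$. Close maps into a manifold are homotopic relative to the set where they agree, so $\Omega_0$ is open. Since $\Omega$ is separable, $\Omega/\Omega_0$ is a countable group, and it lies in $\MM$.

There are uncountably many finitely generated left-orderable groups, for example Hall's central extensions of $\Zz\wr\Zz$ with torsion-free kernel \cite{Hall}. Each acts faithfully on $[0,1]$. Acting diagonally and compactifying embeds each in the full group $\homeo_c(\Rr^n)$. That group therefore has a finitely generated subgroup which does not embed in $\Omega/\Omega_0$. By elementarity so does $Q$. Since $Q$ is simple, its image in $\Omega/\Omega_0$ is trivial.
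\end{proof}

\section{The Group of Homeomorphisms of a Closed Manifold}\label{sec:closed}

We begin with the finitely generated groups of the introduction. They are not contained in $\MM$.

\begin{lem}\label{lem:fg}
If $B$ is a round ball in a chart $W$ then $G(B)$ lies in a $2$-generated group of compactly supported homeomorphisms of $W$. The group $G$ lies in a finitely generated simple subgroup $\Gamma$ of the full group $\homeo_0(M)$.
\end{lem}
\begin{proof}
Choose a round ball $B_0\supseteq\overline B$ in $W$ and translates $B_1$ and $B_2$ of it, the three having disjoint closures. Choose $t\in G(B_0)$ such that the sets $t^iB$, for $i\in\Zz$, are pairwise disjoint with diameters tending to zero. Enumerate $G(B)$ as $g_1,g_2,\dots$ and put $s_0=\prod_it^{2^i}g_it^{-2^i}$. Let $s_1$ and $s_2$ be its translates to $B_1$ and $B_2$, and put $s=s_0s_1^{-1}$. For $i\neq j$ the equation $2^a-2^i=2^b-2^j$ forces $a=i$ and $b=j$, so
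\[[t^{-2^i}st^{2^i},\,t^{-2^j}st^{2^j}]=[g_i,g_j].\]
Since $G(B)$ is perfect it lies in $\langle s,t\rangle$.

Let $\Gamma$ be generated by these pairs for a finite cover of $M$ by round balls. By fragmentation $G\leq\Gamma$. Let $\gamma\neq1$ lie in a normal subgroup of $\Gamma$, and choose a ball $B'$ disjoint from $\gamma B'$. Then $[[g,\gamma],g']=[g,g']$ for $g,g'\in G(B')$. So the normal subgroup contains $G(B')$, and hence $G$. The elements $s_0s_1^{-1}$, $s_1s_2^{-1}$ and their product $s_0s_2^{-1}$ are conjugate under $G$. Thus $s^2=s$ in the quotient, and the quotient is trivial.
\end{proof}

Until Theorem \ref{thm:main}, fix an action of $G$ on a closed connected $n$-manifold $N$. Let $S\subseteq N$ be its support, and for a ball $B\subseteq M$ let $S(B)\subseteq N$ be the support of $G(B)$. The group $G(M\setminus\overline B)$ commutes with $G(B)$ and so permutes the components of $S(B)$. Call a component \emph{dominant} if it is preserved by this group, and let $D(B)$ be the union of the dominant components. Note that $D(gB)=gD(B)$ for $g\in G$, and that $B\subseteq B'$ implies $D(B)\subseteq D(B')$.

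\begin{lem}\label{lem:dominant}
The sets $D(B)$ have the following properties.
\begin{enumerate}
\item\label{pt:disjoint} If $B$ and $B'$ are round balls with disjoint closures in one chart then $D(B)\cap D(B')=\emptyset$.
\item\label{pt:exists} For each $y\in S$ there is $x\in M$ such that $y\in D(B)$ for every ball $B$ containing $x$.
\end{enumerate}
\end{lem}
\begin{proof}
For Point \ref{pt:disjoint} call the chart $W$ and identify $G(W)$ with $Q$. Let $B_1^+$ be a round ball inside the copy of $\square$ in the disc supporting $P_1$, and let $B_1$ be a smaller concentric ball. Put $B_2^+=\eta B_1^+$ and $B_2=\eta B_1$. Periodic extension is a homomorphism $G(B_i^+)\to P_i$ as in Case \ref{pt:copy} of Lemma \ref{lem:ball}. Since stabilisers are saturated, $S(B_i^+)$ lies in the support of $P_i$.

Some element of $G(W)$ carries $B$ into $B_1$ and $B'$ into $B_2$. So it is enough to rule out dominant components $U_1$ of $S(B_1)$ and $U_2$ of $S(B_2)$ that meet. Suppose they exist. The group $G(W)$ preserves each component of $S(W)$, so $\eta U_1$ and $U_2$ are joined by a path in $S(W)$. By compactness this path lies in $S(W')$ for some round ball $W'$ concentric with $B_2$. Choose a radial $k\in G(W\setminus\overline{B_2})$ with $kW'\subseteq B_2^+$. Both $\eta U_1$ and $U_2$ are dominant components of $S(B_2)$, so $k$ preserves them, and it carries the path into $S(B_2^+)$. Hence $U_1$, $U_2$ and $\eta U_1$ lie in one component of the support of $P_1P_2$. This contradicts Theorem \ref{thm:local}.

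Suppose Point \ref{pt:exists} fails for $y$. Then $M$ is covered by balls $B$ with $y\notin D(B)$. Choose a finite cover by balls $B_i$ so small that, for each $i$, the union of the $B_j$ meeting $B_i$ lies in one such $B$. By fragmentation $y$ lies in some $S(B_i)$. Among the components of the sets $S(B_i)$ that contain $y$, choose one that is maximal under inclusion. Call it $U$, and let $i$ be its index.

Let $B_j$ be disjoint from $B_i$ and let $g\in G(B_j)$. If $gU\neq U$ then $g$ moves every point of $U$, so $U$ lies in a component of $S(B_j)$. That component is $g$-invariant and so also contains $gU$, contrary to maximality. Thus $G(B_j)$ preserves $U$. For the ball $B$ associated with $i$, these $B_j$ cover $M\setminus\overline B$. So $G(M\setminus\overline B)$ preserves $U$, and hence also the component of $S(B)$ containing it. This gives $y\in D(B)$, a contradiction.
\end{proof}

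\begin{lem}\label{lem:map}
There is a continuous $G$-equivariant map $f:S\to M$ such that, for every ball $W$, the set $f^{-1}W$ is a union of components of $S(W)$.
\end{lem}
\begin{proof}
Let $f(y)$ be a point $x$ as in Point \ref{pt:exists} of Lemma \ref{lem:dominant}. Let $B$ be a round ball and let $x'\notin\overline B$. Since $M\setminus\overline B$ is connected, an element of $G(M\setminus\overline B)$ carries $x'$ into the chart of $B$. So by Point \ref{pt:disjoint} of that lemma $x'$ lies in a ball $B'$ with $D(B)\cap D(B')=\emptyset$. Therefore
\[f^{-1}B\subseteq D(B)\subseteq f^{-1}\overline B,\]
whatever choices were made. It follows that $f(y)$ is unique and that $f$ is continuous and equivariant.

Regard $W$ as a chart. We have $f^{-1}W\subseteq S(W)$. A path in $S(W)$ starting at $y\in f^{-1}W$ lies in $S(B)$ for some round ball $B$ of $W$ containing $f(y)$. It then lies in $D(B)$, and so in $f^{-1}W$.
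\end{proof}

\begin{lem}\label{lem:cell}
If $W$ is a chart and $U$ is a component of $f^{-1}W$ then $f:U\to W$ is cell-like.
\end{lem}
\begin{proof}
For a ball $B'$ and $g\in G(B')$ let $g^*$ act as $g$ on $f^{-1}B'$ and as the identity on the rest of $N$. By Lemma \ref{lem:map} the frontier of $f^{-1}B'$ is fixed by $G(B')$, so $g\mapsto g^*$ is an action by homeomorphisms. It satisfies $fg^*=gf$.

For $X\subseteq W$ write $U_X=U\cap f^{-1}X$. Let $B$ be a rational open box, and let $X_0\subseteq B$ and $X_1\subseteq W$ be rational closed boxes. Some $g\in G(W\setminus X_0)$ carries $X_1$ into $B$. Write $g=g_1\cdots g_r$ with $g_i\in G(B_i)$, where each ball $B_i$ has compact closure in $W\setminus X_0$, and put $\gamma=g_1^*\cdots g_r^*$. By Lemma \ref{lem:inert} each $g_i^*$ preserves $U$ and acts trivially on $H_*(U)$. Moreover $\gamma$ fixes $U_{X_0}$ pointwise and carries $U_{X_1}$ into $U_B$.

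Thus a cycle in $U_{X_1}$ is homologous in $U$ to a cycle in $U_B$, and a cycle in $U_{X_0}$ that bounds in $U_{X_1}$ also bounds in $U_B$. Since $X_0$ and $X_1$ are arbitrary, $H_*(U_B)\to H_*(U)$ is an isomorphism. By Lemma \ref{lem:proper} the map $f:U\to W$ is a proper surjection.

Now let $G(B_i)$ act by $g\mapsto g^*$ on $U$ and trivially elsewhere. By properness its support lies in a compact subset of $U\setminus U_{X_0}$. So by Lemma \ref{lem:homotopy} the map $\gamma:U\to U$ is homotopic to the identity relative to $U_{X_0}$. Hence every map $(D^k,S^{k-1})\to(U,U_B)$ can be deformed into $U_B$ relative to $S^{k-1}$. That is, $U_B\to U$ is a weak equivalence.

It follows that the universal cover $\widetilde U$, with its map to $W$, satisfies the hypotheses of Lemma \ref{lem:proper} over $\Zz$. So $\widetilde U$ is contractible and maps properly to $W$. Then $\pi_1(U)$ is a finite group acting freely on a contractible manifold, and so is trivial. Therefore $U$ and all the $U_B$ are contractible. By properness each fibre of $f|_U$ has arbitrarily small neighbourhoods of the form $U_B$.
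\end{proof}

For the last step we need the fact that two $n$-manifolds without boundary are homeomorphic if there is a cell-like map from one to the other. See \cite{Sieb} for $n\neq3,4$ and \cite{Quinn} for $n=4$. For $n=3$ it follows from \cite{Arm} and the Poincar\'e conjecture \cite{MT}.

\begin{thm}\label{thm:main}
Let $G$ act non-trivially on a compact connected manifold $N$ with $\dim N\leq n$. Then $\dim N=n$. For each component $O$ of the support there are a connected cover $M'$ of $M$ with $\ev(M)\leq\pi_1(M')$, a lift of the action of $G$ to $M'$, and an equivariant cell-like map $O\to M'$. In particular $O$ is homeomorphic to $M'$.
\end{thm}
\begin{proof}
The group $G$ is generated by copies of $Q$. So by Theorem \ref{thm:local} it fixes $\partial N$ pointwise, and we may extend the action by the identity to the double of $N$ without changing the support. Thus we may assume $N$ is closed, and Theorem \ref{thm:local} gives $\dim N=n$.

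By Lemma \ref{lem:inert} the set $O$ is $G$-invariant. Let $M'$ be the quotient of $O$ obtained by collapsing each component of each fibre of $f$. By Lemma \ref{lem:cell}, for each chart $W$ every component of $O\cap f^{-1}W$ has an open image in $M'$ which maps homeomorphically onto $W$. So $M'\to M$ is a covering and $O\to M'$ is cell-like. The action on $O$ descends to an action on $M'$ that lifts the action on $M$.

Represent an element of $\ev(M)$ by a loop of homeomorphisms based at the identity. Since $\ev(M)$ is countable we may take the loop in $\MM$. Fragment it into isotopies compactly supported in charts $W_i$, with time-one maps $g_i\in G(W_i)$. By Lemmas \ref{lem:inert} and \ref{lem:map} the element $g_i$ preserves each sheet of $M'$ over $W_i$. It therefore acts on $M'$ as the time-one map of the lifted isotopy. The product of the $g_i$ is the identity, so the loop lifts to a loop of homeomorphisms of $M'$. Hence $\ev(M)\leq\pi_1(M')$.
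\end{proof}

\end{document}
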